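\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper,text={150mm,240mm},centering]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\oc}{\mathscr O}
\newcommand{\hs}{\mathscr H}
\newcommand{\ns}{\mathscr N}
\newcommand{\dc}{\mathcal D}
\newcommand{\gk}{\mathfrak g}
\newcommand{\hk}{\mathfrak h}
\newcommand{\nk}{\mathfrak n}
\newcommand{\Bp}{\mathbf B_+}
\newcommand{\GG}{\mathrm{GG}}
\newcommand{\DS}{\mathrm{DS}}
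\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\title{On the Green--Griffiths locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Green--Griffiths locus of every projective manifold which is immersed by its Albanese map together with a period map. It is the closure of the union of the images of products of two curves and of locally symmetric varieties of higher rank. Such a manifold is almost jet ample exactly when this union is empty. For subvarieties of abelian varieties, almost jet ampleness is also equivalent to algebraic hyperbolicity modulo a single prime.

\medskip
\noindent\textsc{R\'esum\'e.}
Nous d\'eterminons le lieu de Green--Griffiths de toute vari\'et\'e projective lisse immerg\'ee par le produit de son application d'Albanese et d'une application de p\'eriodes. C'est l'adh\'erence de la r\'eunion des images des produits de deux courbes et des vari\'et\'es localement sym\'etriques de rang sup\'erieur.
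\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold. By the fundamental vanishing theorem \cite{GG80,Dem97}, every entire curve in $X$ is annihilated by the jet differentials which vanish on an ample divisor. The \emph{Green--Griffiths locus} $\GG(X)$ is the part of $X$ over which these equations have regular solutions to every order (Definition \ref{def:GG}). It contains all entire curves, and it measures how much the equations can say about them. Using only invariant jet differentials gives the \emph{Demailly--Semple locus} $\DS(X)\supset\GG(X)$. Both loci are empty when $X$ is \emph{almost $k$-jet ample} for some $k$, a property which for $k=1$ is the ampleness of the cotangent bundle.

The main known sources of almost jet ample manifolds are \emph{general} members of large families. After the solution of Debarre's conjecture \cite{BD18,Xie18} and Brotbek's work on hypersurfaces \cite{Bro17}, Deng obtained the following result towards the Diverio--Trapani conjecture \cite{Den20} (see \cite{Div26} for obstructions to the conjecture itself).

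\begin{thm}[Deng]
In a polarized manifold of dimension $n$, the intersection of $c$ general hypersurfaces of sufficiently large degree is almost $k$-jet ample for $k\geqslant \frac nc-1$.
\end{thm}

For a \emph{given} manifold, Lang asked whether $\GG(X)$ is just the closure of the union of the entire curves \cite{Lan86}. It need not be: one has $\GG(X)=X$ for a product of two curves, and Diverio--Rousseau \cite{DR15}, extending an example of Green, found a second obstruction.

\begin{thm}[Diverio--Rousseau]\label{thm:DR}
If $X$ is a compact quotient of a bounded symmetric domain of rank at least two, then $\GG(X)=X$.
\end{thm}

This leaves open the question of what the Green--Griffiths locus is. We answer it for a large class of manifolds, by showing that these two obstructions are the only ones. We work under the following hypothesis.
\begin{itemize}
\item[(H)] There are a morphism $a:X\to A$ to an abelian variety and a polarized integral variation of Hodge structure $\V$ on $X$, with local period map $p$, such that $(a,p)$ is an immersion.
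\end{itemize}
Either $A$ or $\V$ may be zero. Thus (H) holds for all submanifolds of abelian varieties, of compact arithmetic quotients of bounded symmetric domains, and of products of these. It also holds for projective bases of smooth families with infinitesimal Torelli.

For a subvariety $W\subset X$, let $\Sigma(W)$ be the union of the images, contained in $W$, of
\begin{itemize}
\item[(P)] the morphisms $C_1\times C_2\to X$ from a product of two smooth projective curves which factor through neither projection;
\item[(S)] the holomorphic immersions $M\to X$, where $M$ is a compact manifold uniformized by a bounded symmetric domain of rank at least two.
\end{itemize}
The image in (P) may be a curve: elliptic curves occur through their group law.

\begin{thmx}\label{A}
Let $X$ be a projective manifold of dimension at least two satisfying {\rm(H)}. Then
\[
\GG(X)=\DS(X)=\overline{\Sigma(X)}\qquad\text{(Zariski closure)}.
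\]
Moreover, $X$ is almost $k$-jet ample for some $k$ if and only if $\Sigma(X)=\varnothing$. If $\V=0$, the maps of type {\rm(S)} can be omitted.
\end{thmx}

There is no assumption of genericity, of large degree or of large codimension. For instance, a smooth surface in a simple abelian threefold never has ample cotangent bundle. By Theorem \ref{A}, it is almost jet ample unless it is a sum of two curves, as is the theta divisor of a Jacobian. In the Hodge-theoretic case one obtains a group-theoretic criterion.

\begin{corx}\label{B}
Suppose that the period map of $\V$ is an immersion, and that its monodromy group has no subgroup isomorphic to $\Z^2$. Then $X$ is almost $k$-jet ample for some $k$.
\end{corx}

One direction of Theorem \ref{A} extends to generically finite maps.

\begin{corx}\label{C}
Let $X$ satisfy {\rm(H)}, and let $Y\to X$ be a morphism from a projective manifold, generically finite onto its image $W$. If $\GG(Y)=Y$, then $\Sigma(W)$ is Zariski dense in $W$. In particular, if $Y$ has maximal Albanese dimension and sums of two curves are not dense in its Albanese image, then $\GG(Y)\neq Y$.
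\end{corx}

Our last result gives an arithmetic meaning to the gap between hyperbolicity and jet ampleness. A projective variety over an algebraically closed field is \emph{algebraically hyperbolic} if there is $\varepsilon>0$ such that every integral curve $C$ in it has geometric genus satisfying $2g(C)-2\geqslant\varepsilon\deg C$.

\begin{thmx}\label{D}
Let $X$ be a smooth, geometrically connected subvariety of dimension at least two of an abelian variety $A$ over a number field. The following are equivalent.
\begin{enumerate}
\item $X_\C$ is almost $k$-jet ample for some $k$.
\item $X_\C$ contains no sum $C_1+C_2$ of two curves of $A_\C$.
\item The geometric reduction of $X$ is algebraically hyperbolic at all but finitely many primes.
\item The geometric reduction of $X$ is algebraically hyperbolic at one prime of good reduction of $A$.
\end{enumerate}
\end{thmx}

We do not obtain new cases of the Green--Griffiths--Lang conjecture, which was recently announced for surfaces \cite{GHX26} and is open in higher dimension. Under (H) the entire curves are already understood, since period maps are constant along them and the Bloch--Ochiai theorem applies. The new point is the exact determination of the base locus of jet differentials.

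Let us describe the proof and what it borrows. The curvature of the Hodge metric is the standard source of positivity for the cotangent bundle \cite{Zuo00,BKT13}. The kernel of the resulting form on $\mathrm P(T_X)$ is the foliation used by Mok for metric rigidity \cite{Mok89}. On abelian varieties the same role is played by the Gauss map \cite{Deb05} and its higher order versions \cite{GG80,Dem97}. On higher jets we use forms which are semipositive only along the kernel of the preceding ones, and we show that this is enough to bound volumes from below. As in \cite{BD18,Bro17,Den20}, Nakamaye's theorem then controls the base locus. The outcome is a holomorphic bidisc on which $(a,p)$ has separated variables. To algebraize it, we apply the Ax--Schanuel theorem of Bakker--Tsimerman \cite{BT19} to an $r\times r$ grid of its points. The periods of the grid depend on $O(r)$ algebraic parameters, while its monodromy group can have dimension of order $r^2$.

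In \S\ref{sec:jets} we introduce the covariant derivatives of a jet and compute the curvature of their norms. In \S\ref{sec:nak} we construct the bidiscs. In \S\ref{sec:main} we algebraize them and prove the results above.

\section{Jet differentials and Hodge derivatives}\label{sec:jets}

From now on $X$ is a projective manifold of dimension at least two satisfying (H), and $\hs$ is an ample line bundle on $X$. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\subsection{Jet spaces and base loci}

We recall some facts from \cite{Dem97}. The Demailly--Semple tower is defined by $(X_0,V_0)=(X,T_X)$ and $X_k=\mathrm P(V_{k-1})$, the bundle of lines, where
\begin{equation}\label{eq:V}
0\to T_{X_k/X_{k-1}}\to V_k\to\oc_{X_k}(-1)\to0 .
\end{equation}
We denote the projections by $\pi_{j,k}:X_k\to X_j$, omit pull-backs, and write line bundles additively when convenient. For $j\geqslant2$ there is an effective divisor $\Delta_j\subset X_j$ with $\oc_{X_j}(1)=\oc_{X_{j-1}}(1)+\Delta_j$. The union of the $\Delta_j$ with $j\leqslant k$ is $X_k^\sing$. Its complement $X_k^\reg$ is the space of \emph{regular} $k$-jets, those with $f'(0)\neq0$, modulo reparametrization. The direct image of $\oc_{X_k}(m)$ on $X$ is the bundle $E_{k,m}T_X^*$ of invariant jet differentials, a subbundle of the Green--Griffiths bundle $E^{\GG}_{k,m}T_X^*$.

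\begin{dfn}\label{def:GG}
Let $\GG_k(X)$ be the Zariski closure of the set of base points of regular $k$-jets which annihilate $H^0(X,E^{\GG}_{k,m}T_X^*\otimes\hs^{-1})$ for all $m$. Put $\GG(X)=\bigcap_k\GG_k(X)$. The locus $\DS(X)$ is defined in the same way from $E_{k,m}T_X^*$. Following \cite{Den20}, $X$ is \emph{almost $k$-jet ample} if there is a line bundle $N=\sum_j a_j\oc_{X_j}(1)$ on $X_k$, with $a_j\in\mathbb N$, whose augmented base locus $\Bp(N)$ lies in $X_k^\sing$.
\end{dfn}

Taking powers of sections shows that the loci do not depend on $\hs$. For $N$ as above, $\oc_{X_k}(\sum a_j)-N$ is effective and supported on $X_k^\sing$. Hence
\begin{equation}\label{eq:sections}
w\in X_k^\reg\setminus\Bp(N)\ \Longrightarrow\ \text{some section of some }\oc_{X_k}(m)\otimes\hs^{-1}\text{ is nonzero at }w.
\end{equation}
We shall use Demailly's weights:
\[
N_1=\oc_{X_1}(1),\qquad N_{k+1}=\oc_{X_{k+1}}(1)+2(N_1+\cdots+N_k)=3N_k+\Delta_{k+1}.
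\]
Thus $N_k=3^{k-1}N_1+B_k$, where $B_k$ is effective with support $X_k^\sing$. We shall see in Lemma \ref{lem:flat} that $N_1$ is semipositive, so that $T_X^*$ is nef. The next lemma is then standard.

\begin{lem}\label{lem:nef}
Every $N_k$ is nef.
\end{lem}

\begin{proof}
Put $P_k=2(N_1+\cdots+N_k)$ and $P_0=0$. Assume that $P_{k-1}$ and $V_{k-1}^*\otimes P_{k-1}$ are nef. Then $N_k=\oc_{X_k}(1)+P_{k-1}$ and $P_k$ are nef. The bundle $T^*_{X_k/X_{k-1}}\otimes N_k^{\otimes2}$ is a quotient of $\Lambda^2(V_{k-1}^*\otimes P_{k-1})$, and $\oc_{X_k}(1)+P_k=3N_k$. By the dual of \eqref{eq:V}, $V_k^*\otimes P_k$ is nef.
\end{proof}

\subsection{Hodge derivatives}

Consider the flat bundle of Lie algebras $\mathfrak a=\End(\V_\C)\oplus\Lie A$, in which $\Lie A$ is constant and central. Give it the Hodge metric and a constant metric on $\Lie A$. This metric is real analytic. Let $\theta$ be the $\mathfrak a$-valued $(1,0)$-form whose components are the Higgs field and $da$, and let $\theta^*$ be the adjoint of the Higgs field. The flat connection of $\mathfrak a$ is
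\[
\nabla=D+\ad\theta+\ad\theta^*,
\]
where $D$ preserves the metric, the bracket and the Hodge types. The form $\theta$ takes values in $\mathfrak a'=\End^{-1,1}\oplus\Lie A$, and (H) says that it is injective. By comparing types, a section $\tau$ of $\mathfrak a'$ is $\nabla$-parallel if and only if
\begin{equation}\label{eq:parallel}
D\tau=0,\qquad[\theta,\tau]=0,\qquad[\theta^*,\tau]=0 .
\end{equation}

Pull everything back by a holomorphic germ $f(u,z)$ in two variables, and write $\theta=\theta_udu+\theta_zdz$. The equation $\nabla^2=0$ and the closedness of $da$ give
\begin{equation}\label{eq:structure}
\begin{gathered}
[\theta_u,\theta_z]=0,\qquad D_u\theta_z=D_z\theta_u,\qquad D_{\bar u}\theta_z=D_z\theta_u^*=0,\\
[D_u,D_z]=0,\qquad[D_{\bar u},D_z]=\ad[\theta_z,\theta_u^*].
\end{gathered}
\end{equation}
Likewise $[D_{\bar u},D_u]=\ad[\theta_u,\theta_u^*]$, whence the Bochner formula
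\begin{equation}\label{eq:bochner}
\partial_u\partial_{\bar u}|\tau|^2=|D_u\tau|^2+\big|[\theta_u^*,\tau]\big|^2
\qquad\text{if }D_{\bar u}\tau=0\text{ and }[\theta_u,\tau]=0 .
\end{equation}

The \emph{Hodge derivatives} of a regular germ $f(z)$ are
\[
\tau_j=(D_z^j\theta_z)|_{z=0}\in\mathfrak a'_{f(0)},\qquad j\geqslant0 .
\]
The vector $\tau_j$ depends only on the $(j+1)$-jet of $f$, and $\tau_0\neq0$. The change $z\mapsto cz$ multiplies $\tau_j$ by $c^{j+1}$. For $j\geqslant1$, the change $z\mapsto z+cz^{j+1}$ fixes $\tau_0,\dots,\tau_{j-1}$ and adds $(j+1)!\,c\,\tau_0$ to $\tau_j$. Hence a regular $k$-jet has a \emph{normal} parametrization, unique up to scaling, in which $\tau_j\perp\tau_0$ for $1\leqslant j<k$. Using it, define real analytic functions and closed forms on $X_k^\reg$ by
\[
\rho_j=\frac{|\tau_j|^2}{|\tau_0|^{2j+2}},\qquad\Theta_j=dd^c\log(1+\rho_j)\qquad(1\leqslant j<k).
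\]
Let also $\Theta_0$ be the curvature form of $N_1$, given by $dd^c\log|\tau_0|^2$ for any local holomorphic choice of $f'(0)$.

\begin{lem}\label{lem:growth}
Let $\sigma$ be the canonical section of $B_k$, endowed with a smooth metric. There is $e>0$ such that the functions $(1+\rho_j)\|\sigma\|^{2e}$ are bounded.
\end{lem}

\begin{proof}
By compactness we may work over a compact subset of a chart $(x_1,\dots,x_n)$, on the closed subset of $X_k$ where $|x_1'|=\max_i|x_i'|$. Take $x_1$ as the parameter. Near this subset, the functions $d^lx_i/dx_1^l$ with $l\leqslant k$ are meromorphic with poles only on $X_k^\sing$. They are therefore bounded by a power of $\|\sigma\|^{-1}$. The $\tau_j$ are polynomials in them with smooth coefficients, and $|\tau_0|$ is bounded below. Finally, the passage to a normal parametrization is polynomial in the $\tau_j$, their conjugates and $|\tau_0|^{-2}$.
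\end{proof}

\subsection{Flat discs}

\begin{dfn}
Let $0\leqslant j\leqslant k$. A holomorphic disc $u\mapsto w(u)$ in $X_k^\reg$ is \emph{flat of order $j$} if it is locally represented by a holomorphic family of germs $f(u,\cdot)$ for which $\tau_0,\dots,\tau_{j-1}$ are $\nabla$-parallel along $u\mapsto f(u,0)$. Every disc is flat of order $0$.
\end{dfn}

\begin{lem}\label{lem:flat}
Let $0\leqslant j<k$, and let $w$ be flat of order $j$. Then $w^*\Theta_j\geqslant0$. Moreover, $w^*\Theta_j\equiv0$ if and only if $w$ is flat of order $j+1$.
\end{lem}

\begin{proof}
We first show that any holomorphic family with $\tau_0,\dots,\tau_{j-1}$ parallel satisfies
\begin{equation}\label{eq:key}
D_{\bar u}\tau_j=0,\qquad[\theta_u,\tau_j]=0 .
\end{equation}
By \eqref{eq:structure},
\[
D_{\bar u}D_z^j\theta_z=\sum_{l+m=j-1}D_z^l\big[[\theta_z,\theta_u^*],D_z^m\theta_z\big].
\]
Since $D_z\theta_u^*=0$, at $z=0$ this is a sum of terms $[[\tau_b,\theta_u^*],\tau_c]$ with $b+c=j-1$. They vanish by \eqref{eq:parallel}. Next apply $D_z^j$ to $[\theta_u,\theta_z]=0$. For $1\leqslant l\leqslant j$ we have $D_z^l\theta_u|_{z=0}=D_u\tau_{l-1}=0$, so that only the term $[\theta_u,\tau_j]$ is left. This proves \eqref{eq:key}, and \eqref{eq:bochner} applies to $\tau_j$.

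Let $j=0$. By \eqref{eq:bochner} and the Cauchy--Schwarz inequality, $\log|\tau_0|^2$ is subharmonic. If it is harmonic, rescale $z$ by a holomorphic function of $u$ so that $|\tau_0|=1$. Then \eqref{eq:bochner} shows that $\tau_0$ is parallel.

Let $j\geqslant1$. The scalar products of $\tau_0,\dots,\tau_{j-1}$ are constant. After a reparametrization independent of $u$, we may thus assume that $|\tau_0|=1$ and that $\tau_1,\dots,\tau_{j-1}\perp\tau_0$. By \eqref{eq:key}, the function $c(u)=\langle\tau_j,\tau_0\rangle$ is holomorphic. The change $z\mapsto z-c(u)z^{j+1}/(j+1)!$ therefore gives a holomorphic family with $\tau_j\perp\tau_0$. For this family $\rho_j=|\tau_j|^2$, and \eqref{eq:bochner} yields
\[
\partial_u\partial_{\bar u}\log(1+\rho_j)\geqslant\frac{|D_u\tau_j|^2+|[\theta_u^*,\tau_j]|^2}{(1+\rho_j)^2}.
\]
So $w^*\Theta_j\geqslant0$, and its vanishing makes $\tau_j$ parallel.

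Conversely, if $\tau_0,\dots,\tau_j$ are parallel, their scalar products are constant, and $w^*\Theta_j=0$.
\end{proof}

We now show that the jets along a flat disc differ by a translation. Trivialize $\V$ locally by $\nabla$. Let $\dc$ be the period domain, $\check\dc$ its compact dual, and $\mathbf G$ the automorphism group of the polarization. For $\lambda\in\dc$ put
\[
\nk_\lambda=\bigoplus_{q>0}(\Lie\mathbf G_\C)_\lambda^{-q,q}.
\]
The map $\xi\mapsto\exp(\xi)\lambda$ is an open embedding of $\nk_\lambda$ in $\check\dc$. By (H), a local lift $\iota$ of $(a,p)$ embeds a germ of $X$ in $\Lie A\times\dc$.

\begin{lem}\label{lem:translate}
Let $f(u,z)$ be a holomorphic family for which $\tau_0,\dots,\tau_{k-1}$ are parallel, and write $\iota f(u,0)=(\alpha(u),\lambda(u))$. There are polynomials $\beta(z)$ and $\xi(z)$, vanishing at $0$, with coefficients in $\Lie A$ and in $\bigcap_u\nk_{\lambda(u)}$ respectively, such that
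\[
\iota f(u,z)\equiv\big(\alpha(u)+\beta(z),\ \exp(\xi(z))\lambda(u)\big)\pmod{z^{k+1}}.
\]
In particular, an immersed flat disc of order $k$ in $X_k^\reg$ projects to an immersed disc in $X$.
\end{lem}

\begin{proof}
Fix $u$, and write $\iota f=(\alpha+\beta(z),n(z)\lambda)$ with $n(z)\in\exp\nk_\lambda$ and $n(0)=1$. Put $\mu=n^{-1}n'$. We claim that
\begin{equation}\label{eq:mu}
\tau_j=\big(\mu^{(j)}(0),\beta^{(j+1)}(0)\big).
\end{equation}
We may compute with real analytic germs modulo $\bar z$, since $\partial_z$ preserves this ideal. Modulo $\bar z$ the conjugate Hodge filtration is constant, and it is preserved by $\exp\nk_\lambda$. Hence the Hodge decomposition at $z$ is the image under $n(z)$ of the one at $0$. If $v$ has pure type at $0$, then $\partial_z(nv)=n\mu v$ has no component of that type. Therefore $D_z(nv)\equiv0$ and the Higgs field is $\equiv n\mu n^{-1}$, which proves \eqref{eq:mu}.

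By hypothesis, the left side of \eqref{eq:mu} does not depend on $u$ for $j<k$. So the $k$-jets of $\beta$ and of $\xi=\log n$ do not depend on $u$. The last assertion follows, because the $k$-jet is then a holomorphic function of $(\alpha(u),\lambda(u))$.
\end{proof}

\section{Nakamaye's theorem and split bidiscs}\label{sec:nak}

\subsection{The null foliation}

Let $k\geqslant1$, and let $Z\subset X_k^\reg$ be an irreducible locally closed algebraic subset of dimension $m$, with closure $\overline Z\subset X_k$.

\begin{prop}\label{prop:foliation}
There are a dense open subset $U(Z)\subset Z^\sm$, for the usual topology, and a smooth foliation $\ns(Z)$ of $U(Z)$ by complex submanifolds, of constant complex rank $d(Z)$, with the following properties.
\begin{enumerate}
\item A holomorphic disc in $U(Z)$ is tangent to $\ns(Z)$ if and only if it is flat of order $k$.
\item If $d(Z)=0$, then $N_k^m\cdot\overline Z>0$.
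\end{enumerate}
\end{prop}

\begin{proof}
We construct closed real analytic forms $S_0=1,S_1,\dots,S_k$ on $Z^\sm$, none identically zero. On the dense open set $U_j=\{S_j\neq0\}$, the form $S_j$ will be a positive volume form on $T_Z/\ns_j$, for a complex subbundle $\ns_j$. The discs tangent to $\ns_j$ will be the flat discs of order $j$.

Suppose that $S_j$ is constructed, with $j<k$. As $S_j$ is closed, $\ns_j$ is integrable, and its leaves are complex submanifolds. By Lemma \ref{lem:flat}, $\Theta_j$ is semipositive on $\ns_j$. Let $r_j$ be the maximal rank of this restriction. The form $S_j\wedge\Theta_j^r$ depends only on the restriction, so it is positive for all $r$ and zero for $r>r_j$. Put $S_{j+1}=S_j\wedge\Theta_j^{r_j}$, and let $\ns_{j+1}$ be the kernel of $\Theta_j|_{\ns_j}$ over $U_{j+1}$. Lemma \ref{lem:flat} completes the induction. We obtain (1) with $U(Z)=U_k$ and $\ns(Z)=\ns_k$.

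Assume that $d(Z)=0$, so that $S_k$ has top degree. Choose a resolution $\hat Z\to\overline Z$ which is an isomorphism over $Z^\sm$, such that $\hat Z\setminus Z^\sm$ is a divisor. With $e$ as in Lemma \ref{lem:growth}, put
\[
\Xi_0=3^{k-1}\Theta_0,\qquad\Xi_j=3^{k-1}\Theta_0+\tfrac1e\Theta_j\quad(j\geqslant1).
\]
Each $\Xi_j$ is the sum of a smooth representative of $c_1(N_k)$ and of $dd^c\psi_j$, where $\psi_0=\log\|\sigma\|^2$ and $\psi_j=\psi_0+\frac1e\log(1+\rho_j)$ are bounded above. Since $\Theta_0^{r_0+1}=0$, we can write a positive multiple of $S_k$ as $\Omega_1\wedge\cdots\wedge\Omega_m$, where every $\Omega_i$ is one of the $\Xi_j$ and every partial product $T_i=\Omega_1\wedge\cdots\wedge\Omega_i$ is a closed positive form.

Let $\eta$ be a K\"ahler form on $\hat Z$ and let $\delta>0$. By Lemma \ref{lem:nef}, the class $c_1(N_k)+\delta[\eta]$ contains a K\"ahler form $\omega$. We claim that
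\begin{equation}\label{eq:mass}
\int_{Z^\sm}T_i\wedge\omega^{m-i}\leqslant\int_{Z^\sm}T_{i-1}\wedge\omega^{m-i+1}.
\end{equation}
Write $\Omega_i+\delta\eta=\omega+dd^c\psi$ with $\psi$ bounded above. Choose a smooth function $\chi$ on $Z^\sm$ which tends to $-\infty$ at the boundary and satisfies $dd^c\chi\geqslant-\delta\eta$. Then $v=\psi+\chi$ tends to $-\infty$ at the boundary, and $\omega+dd^cv\geqslant\Omega_i$. Let $\kappa$ be a smooth convex function, constant on $(-\infty,-1]$, with $\kappa(t)=t$ for $t\geqslant1$. For $v_t=\kappa(v+t)$ we have
\[
(\omega+dd^cv_t)\wedge T_{i-1}\geqslant\kappa'(v+t)\,T_i\geqslant0 .
\]
As $v_t$ is constant outside a compact subset of $Z^\sm$, Stokes' formula gives $\int dd^cv_t\wedge T_{i-1}\wedge\omega^{m-i}=0$. Letting $t\to+\infty$ proves \eqref{eq:mass}.

It follows that $0<\int T_m\leqslant(c_1(N_k)+\delta[\eta])^m$. The form $T_m$ does not depend on $\delta$, and (2) follows.
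\end{proof}

\begin{lem}\label{lem:compare}
Let $l\geqslant k$, and let $Z'\subset X_l^\reg$ be irreducible and mapped dominantly to $Z$. At a point of $U(Z')$ over $U(Z)$, the germ of the leaf of $\ns(Z')$ is immersed in the leaf of $\ns(Z)$. In particular $d(Z')\leqslant d(Z)$. Moreover, the image of $U(Z')$ contains a dense open subset of $U(Z)$.
\end{lem}

\begin{proof}
Flat discs project to flat discs, and immersed ones remain immersed by Lemma \ref{lem:translate}. This gives the first assertion. The map $Z'\to Z$ is a submersion from a Zariski open subset onto a Zariski open subset. This gives the last assertion, and hence the inequality.
\end{proof}

\subsection{Split bidiscs in the base locus}

\begin{dfn}
A \emph{split bidisc} is a holomorphic map $\varphi$ from a small bidisc centered at the origin to $X$, of the form
\begin{equation}\label{eq:split}
\iota\varphi(u,z)=\big(\alpha(u)+\beta(z),\ \exp(\xi(z))\lambda(u)\big).
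\end{equation}
Here $(\alpha,\lambda)$ and $(\beta,\xi)$ are holomorphic and nonconstant, $(\beta,\xi)(0)=0$, and $\xi(z)\in\nk_{\lambda(u)}$ for all $(u,z)$.
\end{dfn}

All the maps $\varphi(\cdot,z)$ and $\varphi(u,\cdot)$ are then nonconstant. We shall need Nakamaye's theorem \cite{Nak00} in the following form; see \cite[\S10.3]{Laz04}, and \cite{Bir17} for singular varieties.

\begin{thm}[Nakamaye]\label{thm:nak}
Let $N$ be a nef line bundle on a projective variety. Every irreducible component $Z$ of $\Bp(N)$ satisfies $N^{\dim Z}\cdot Z=0$.
\end{thm}

Fix an irreducible subvariety $W\subset X$ of positive dimension; for Theorem \ref{A} one takes $W=X$. Let $W_k^\circ\subset X_k^\reg$ be the set of regular jets of $W^\sm$, and let $W_k$ be its closure in $X_k$. Put
\[
\mathcal B_k=\Bp(N_k|_{W_k})\cap W_k^\circ .
\]

\begin{lem}\label{lem:monotone}
One has $\pi_{k,k+1}(\mathcal B_{k+1})\subset\mathcal B_k$.
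\end{lem}

\begin{proof}
Let $w\in W_{k+1}^\circ$ have image outside $\mathcal B_k$. On $W_k$ write $N_k\sim_\Q L+E$, where $L$ is ample and $E$ is effective and avoids this image. As $\Delta_{k+1}$ is relatively ample, $3L+\varepsilon\Delta_{k+1}$ is ample on $W_{k+1}$ for small $\varepsilon>0$. The difference between $N_{k+1}$ and this class is $3E+(1-\varepsilon)\Delta_{k+1}$, which avoids $w$.
\end{proof}

For fixed $k\geqslant0$, the Zariski closures of $\pi_{k,l}(\mathcal B_l)$ in $W_k^\circ$ thus decrease with $l$. They are equal to some $Y_k$ for $l\gg0$, and the image of $Y_{k+1}$ is dense in $Y_k$. Put $Y(W)=Y_0\subset W^\sm$.

\begin{thm}\label{thm:bidisc}
The centers of the split bidiscs contained in $W$ include a Zariski dense subset of $Y(W)$.
\end{thm}

\begin{proof}
Let $Z_0$ be a component of $Y_0$. Choose components $Z_k$ of $Y_k$ such that each $Z_{k+1}$ dominates $Z_k$. For $k\geqslant1$, the variety $Z_k$ is dominated by a component $Z'$ of some $\mathcal B_l$. Theorem \ref{thm:nak} and Proposition \ref{prop:foliation} give $d(Z')\geqslant1$. By Lemma \ref{lem:compare}, the integers $d(Z_k)$ are positive and nonincreasing. They are constant for $k\geqslant k_0$, say.

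By Lemma \ref{lem:compare} and Baire's theorem, the points $w\in U(Z_{k_0})$ which lie in the image of $U(Z_l)$ for all $l\geqslant k_0$ are dense. Their images $x$ are dense in $Z_0$. Fix such a point $w$, and a small immersed disc through $w$ in its leaf. Since the ranks are equal, for each $l\geqslant k_0$ the germ of this disc lifts to a leaf of $\ns(Z_l)$, hence to a flat disc of order $l$. All these lifts have the same nonconstant projection to $X$, which we write as $(\alpha(u),\lambda(u))$.

Put $\nk=\bigcap_u\nk_{\lambda(u)}$. By real analyticity, $\nk$ does not change when the disc is shrunk. Consider the analytic germ
\[
\mathcal T=\big\{(b,\xi)\in(\Lie A\times\nk,0)\ \big|\ (\alpha(u)+b,\exp(\xi)\lambda(u))\in\iota(W)\text{ for all small }u\big\}.
\]
We give it the structure defined by the Taylor coefficients in $u$ of the equations of $\iota(W)$. By Lemma \ref{lem:translate}, $\mathcal T$ contains a regular $l$-jet for every $l$. So its local ring is not Artinian, and $\mathcal T$ contains a nonconstant holomorphic germ $(\beta(z),\xi(z))$. Formula \eqref{eq:split} now defines a split bidisc in $W$ centered at $x$.
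\end{proof}

\section{On the Green--Griffiths locus}\label{sec:main}

\subsection{Products and locally symmetric varieties}

The following inclusion is essentially due to Diverio--Rousseau \cite{DR15}. We give the argument in the form we need.

\begin{lem}\label{lem:easy}
One has $\Sigma(X)\subset\GG(X)$.
\end{lem}

\begin{proof}
Let $P$ be a section of $E^{\GG}_{k,m}T_X^*\otimes\hs^{-1}$.

Let $\phi:C_1\times C_2\to X$ be of type (P). By the rigidity lemma, $\phi$ is nonconstant on every $C_1\times\{c\}$. Fix $c\in C_2$ and a local coordinate at $c$. Evaluating $P$ on the jets of $\phi(u,\cdot)$ at $c$ gives a section of the negative line bundle $\phi(\cdot,c)^*\hs^{-1}$ on $C_1$. This section is zero. The jets are regular for general $(u,c)$, so the image of $\phi$ lies in $\GG(X)$.

Let $M\to X$ be of type (S). After a finite cover, we may assume that $\pi_1(M)$ preserves an irreducible factor of the universal cover. Let $Z\subset\mathrm P(T_M)$ be the set of directions of the minimal discs of this factor. This is Mok's characteristic bundle \cite{Mok89}, a compact complex submanifold invariant under parallel transport. Minimal discs are open subsets of lines in the compact dual. They therefore define a holomorphic foliation of $Z$ with tangent bundle $\oc_Z(-1)$.

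The restriction of $P$ to the jets of parametrized leaves is a section of a vector bundle on $Z$ filtered by line bundles $\oc_Z(j)\otimes\hs^{-1}$ with $j\geqslant0$. If it were nonzero, one of these line bundles would have a section. Then $\oc_Z(1)$ would be big, since it is ample relative to $M$ and $\hs$ is ample on $M$. But the rank is at least two, so by the polydisc theorem each direction in $Z$ has zero bisectional curvature with some nonzero vector. The horizontal lift of that vector is tangent to $Z$, and lies in the kernel of the semipositive curvature form of $\oc_Z(1)$. Thus $\oc_Z(1)$ is nef with zero top self-intersection, and is not big. Hence $P$ vanishes on all the minimal discs considered, and these cover $M$.
\end{proof}

\subsection{Algebraization of split bidiscs}

We recall some facts about a polarized integral variation of Hodge structure on a smooth connected algebraic variety $Y$; see \cite{Del71,And92,BT19}. The identity component $G$ of its algebraic monodromy group is a semisimple $\Q$-group, normalized by the generic Mumford--Tate group. After a finite \'etale cover, $\gk=\Lie G$ and each of its $\Q$-simple ideals $\gk_i=\Lie G_i$ underlie subvariations of the endomorphism variation. The lifted period map takes values in one $G(\R)^+$-orbit $\dc_G=\prod_i\dc_i$, which is open in a flag variety $\check\dc_G$ of $G_\C$. A point of $\dc_i$ is determined by the Hodge filtration of $\gk_i$, and $\dim\dc_i=\dim\gk_{i,\C}/F^0$.

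The next statement is an immediate consequence of \cite[Theorem 1.1]{BT19}, because a Zariski dense subset lies in no proper weak Mumford--Tate subvariety.

\begin{thm}[Bakker--Tsimerman]\label{thm:BT}
Let $\Psi$ be a holomorphic map from a polydisc to $Y$ with Zariski dense image. If a lift of the period map along $\Psi$ takes values in an algebraic subset $Q$ of the compact dual, then $\dim\dc_G\leqslant\dim Y+\dim Q$.
\end{thm}

\begin{thm}\label{thm:alg}
Let $\varphi$ be a split bidisc and let $R\subset X$ be the Zariski closure of its image. Then $\Sigma(R)=R$. If $\V=0$, then $R$ is covered by images of type {\rm(P)}.
\end{thm}

\begin{proof}
We may replace $X$ by a finite \'etale cover, and assume that the monodromy lies in a torsion-free arithmetic subgroup $\Gamma\subset\mathbf G(\Q)$. Then
\[
(a,p):X\to A\times\Gamma\backslash\dc
\]
is finite and unramified. Let $G$ be the connected algebraic monodromy group on a resolution of $R$. Put $\Gamma_i=\Gamma\cap G_i(\R)^+$ and $M_i=\Gamma_i\backslash\dc_i$. The product of the $\Gamma_i$ has finite index in $\Gamma\cap G(\Q)$. So, on a finite \'etale cover $R'$ of the resolution, the period map factors as
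\[
R'\xrightarrow{(p_i)}\prod_iM_i\longrightarrow\Gamma\backslash\dc,
\]
where the second arrow is an immersion. Near a general point $(u_0,z_0)$, the map $\varphi$ lifts to $R'$ with Zariski dense image. We keep the name $\varphi$ for the lift.

Divide the indices into three sets. Let $I_1$ consist of those $i$ for which $p_i\varphi$ does not depend on $z$. Let $I_2$ consist of the remaining $i$ for which $p_i\varphi$ does not depend on $u$. Let $I_3$ consist of those $i$ for which $p_i\varphi$ depends on both variables. Write $M^{(\nu)}=\prod_{i\in I_\nu}M_i$ and $p^{(\nu)}:R'\to M^{(\nu)}$.

Let $R_1,R_2\subset R'$ be the Zariski closures of the images of $\varphi(\cdot,z_0)$ and $\varphi(u_0,\cdot)$. Let $T\subset R_1\times R_2\times R'$ be the Zariski closure of the image of
\[
(u,z)\mapsto\big(\varphi(u,z_0),\varphi(u_0,z),\varphi(u,z)\big).
\]
It is irreducible, and it surjects onto $R_1\times R_2$ and onto $R'$. With $a_0=a\varphi(u_0,z_0)$, the relations
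\begin{equation}\label{eq:relations}
a(x_3)=a(x_1)+a(x_2)-a_0,\qquad p^{(1)}(x_3)=p^{(1)}(x_1),\qquad p^{(2)}(x_3)=p^{(2)}(x_2)
\end{equation}
hold on this image. By Chow's theorem they hold on $T$. As $R'\to A\times\prod M_i$ is generically finite onto its image, so is
\[
h:T\to R_1\times R_2\times M^{(3)},\qquad(x_1,x_2,x_3)\mapsto\big(x_1,x_2,p^{(3)}(x_3)\big).
\]

\begin{claim}\label{claim:grid}
The map $h$ is surjective.
\end{claim}

\begin{proof}
Put $s=\dim T-\dim R_1-\dim R_2$. It suffices to prove that $s\geqslant\dim M^{(3)}$. For $r\geqslant1$ consider the grid
\[
\Psi(u_1,\dots,u_r,z_1,\dots,z_r)=\big(\varphi(u_b,z_c)\big)_{1\leqslant b,c\leqslant r}\in(R')^{r^2}.
\]
Let $Y$ be the smooth locus of the Zariski closure of its image, and restrict $\Psi$ to a polydisc which it maps into $Y$. Give $Y$ the direct sum of the $r^2$ pull-backs of $\V$, and let $H\subset G^{r^2}$ be the connected algebraic monodromy group.

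The coordinates of $\varphi(u_b,z_c)$ have transcendence degree $s$ over those of $\varphi(u_b,z_0)$ and $\varphi(u_0,z_c)$. Hence
\[
\dim Y\leqslant r(\dim R_1+\dim R_2)+r^2s .
\]
By \eqref{eq:split}, the lifted period map along $\Psi$ takes values in the set of points $(g_c\lambda_b)_{b,c}$ with $g_c\in\mathbf G(\C)$ and $\lambda_b\in\check\dc$. Its Zariski closure has dimension at most $r(\dim\mathbf G+\dim\check\dc)$. Theorem \ref{thm:BT} gives
\begin{equation}\label{eq:upper}
\dim\dc_H\leqslant r^2s+O(r).
\end{equation}

Each projection $Y\to R'$ is dominant, so each projection $\hk=\Lie H\to\gk$ is surjective. For a triple $(i,b,c)$, compose the $(b,c)$-th projection with $\gk\to\gk_i$. The result is a surjective morphism of Lie algebras and of variations of Hodge structure. It is an isomorphism on exactly one $\Q$-simple ideal $\hk_{i,b,c}$ of $\hk$, and zero on the others.

The ideals $\hk_{i,b,c}$ with $i\in I_3$ are pairwise distinct. Indeed, along $\Psi$ the Hodge filtration of $\hk_{i,b,c}$ depends on both $u_b$ and $z_c$ and on no other variable, so the ideal determines $(b,c)$. For fixed $(b,c)$ it determines $i$, because $\hk\to\bigoplus_i\gk_i$ is surjective. Therefore
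\[
\dim\dc_H\geqslant r^2\sum_{i\in I_3}\dim\dc_i=r^2\dim M^{(3)} .
\]
Comparing with \eqref{eq:upper} as $r\to\infty$ proves the claim.
\end{proof}

\begin{claim}\label{claim:rank}
For $i\in I_3$, the manifold $M_i$ is compact and $\dc_i$ is a bounded symmetric domain of rank at least two.
\end{claim}

\begin{proof}
By Claim \ref{claim:grid}, the horizontal map $p_i:R'\to M_i$ is surjective. So $M_i$ is compact, and its horizontal distribution is the whole tangent bundle. The Hodge types of $\gk_i$ are thus $(-1,1)$, $(0,0)$ and $(1,-1)$, and $\dc_i$ is a bounded symmetric domain.

To find the rank we return to the origin of the bidisc. By analytic continuation from $(u_0,z_0)$, the point $\exp(\xi(z))\lambda(u)$ always lies in $\check\dc_G$ and makes the ideals of $\gk$ sub-Hodge structures. The $G(\R)^+$-orbit of such a point is open in $\check\dc_G$, so by connectedness these points lie in $\dc_G$. Near $o=\lambda(0)$ we have $\check\dc_G=\exp(\gk_\C\cap\nk_o)\,o$, and hence $\xi(z)\in\gk_\C$. Its component $\xi_i(z)$ lies in $\gk_{i,\C}\cap\nk_{\lambda(u)}$ for every $u$, and $p_i\varphi$ lifts to $\exp(\xi_i(z))\lambda_i(u)$. Since $i\in I_3$, the map $\xi_i$ is nonzero and $\lambda_i$ is nonconstant.

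Suppose that $\dc_i$ has rank one. Then it is the ball of negative lines $\ell$ in a Hermitian space of signature $(q,1)$, and $\gk_{i,\C}\cap\nk_\lambda=\operatorname{Hom}(\ell,\ell^\perp)$. A nonzero element of this space has kernel $\ell^\perp$, and so it determines $\ell$. Thus $\lambda_i$ is constant, a contradiction.
\end{proof}

Let $\hat R_\nu$ be a resolution of $R_\nu$, and put $Q=\hat R_1\times\hat R_2\times M^{(3)}$. Map this compact manifold to $A\times\Gamma\backslash\dc$ by
\[
(x_1,x_2,y)\mapsto\Big(a(x_1)+a(x_2)-a_0,\ \big(p^{(1)}(x_1),p^{(2)}(x_2),y\big)\Big).
\]
The fibre product of $Q$ and $X$ over $A\times\Gamma\backslash\dc$ is finite and unramified over $Q$. By \eqref{eq:relations}, the strict transform of $T$ in $\hat R_1\times\hat R_2\times R'$ maps to it. Its image $Q'$ is irreducible and has image $R$ in $X$. By Claim \ref{claim:grid}, $Q'$ surjects onto $Q$. As $Q'\to Q$ is locally a closed embedding and $Q$ is smooth, $Q'\to Q$ is finite \'etale.

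So $Q'$ is dominated by a product of finite \'etale covers of $\hat R_1$, $\hat R_2$ and the $M_i$ with $i\in I_3$, and this product maps onto $R$. If there is an index $i\in I_3$, the slices in the direction of $M_i$ are immersed in $X$. They are of type (S) by Claim \ref{claim:rank}, and they cover $R$. Suppose that $I_3=\varnothing$, as happens when $\V=0$. Then $R$ is the image of a product of two projective manifolds. The map is nonconstant on each factor, because $\varphi(\cdot,z_0)$ and $\varphi(u_0,\cdot)$ are nonconstant. Restricting it to products of suitable curves covers $R$ by images of type (P).
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Theorems \ref{thm:bidisc} and \ref{thm:alg} give, for every irreducible $W\subset X$ of positive dimension,
\begin{equation}\label{eq:YW}
Y(W)\subset\overline{\Sigma(W)},
\end{equation}
where only maps of type (P) are needed if $\V=0$. By \eqref{eq:sections} we have $\DS(X)\subset Y(X)$. Together with Lemma \ref{lem:easy}, this yields
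\[
\overline{\Sigma(X)}\subset\GG(X)\subset\DS(X)\subset Y(X)\subset\overline{\Sigma(X)}.
\]
If $X$ is almost $k$-jet ample, then $\DS(X)=\varnothing$ by \eqref{eq:sections}, and so $\Sigma(X)=\varnothing$. Conversely, if $\Sigma(X)=\varnothing$, then $Y(X)=\varnothing$. Hence $\mathcal B_k=\varnothing$ for $k\gg0$, which says that $\Bp(N_k)\subset X_k^\sing$.\qed

\subsection{Proof of Corollaries \ref{B} and \ref{C}}

\begin{proof}[Proof of Corollary \ref{B}]
We show that $\Sigma(X)=\varnothing$. On a projective manifold, a variation with nonconstant period map has infinite monodromy. A map of type (P) would therefore give two commuting, infinite, finitely generated subgroups of the monodromy group. The identity components of their Zariski closures are semisimple and commute, so they have finite intersection. An element of infinite order in each subgroup then produces a copy of $\Z^2$.

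Consider a map $M\to X$ of type (S). If the lattice $\pi_1(M)$ is reducible, we are back to type (P). If it is irreducible, its monodromy representation has finite kernel by the normal subgroup theorem \cite{Mar91}. Since $\pi_1(M)$ contains $\Z^2$ \cite{PR72}, this is again excluded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $g:Y\to W$ be the given map, and suppose that $\Sigma(W)$ is not dense. By \eqref{eq:YW}, $\mathcal B_k$ does not dominate $W$ for $k\gg0$. As in \eqref{eq:sections}, there are then sections of some $\oc_{X_k}(m)\otimes\hs^{-1}$ on $W_k$ with no common zero on $W_k^\circ$ over a dense Zariski open subset of $W$.

Let $s$ be one of them, and let $Y^\circ$ be a dense Zariski open set on which $g$ is \'etale to $W^\sm$. Let $f$ be a nonconstant germ in $Y$ which meets $Y^\circ$, and write $(gf)_{[j]}$ for the lift of $gf$ to $X_j$. The expression
\[
P_s(f)=s\big((gf)_{[k]}\big)\cdot\big((gf)_{[k-1]}'\big)^m
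\]
is holomorphic along $f$. Over $Y^\circ$ it defines an algebraic invariant jet differential with values in $g^*\hs^{-1}$. Testing on general germs transverse to a divisor of $Y$ shows that $P_s$ has no poles. Since $g^*\hs$ is big, we may multiply a power of each $P_s$ by a fixed section to obtain values in the dual of an ample line bundle. These jet differentials have no common regular zero over a dense Zariski open subset of $Y$. Thus $\GG(Y)\neq Y$.

For the last assertion take $X=\operatorname{Alb}(Y)$ and $\V=0$. A morphism from a product of two curves to an abelian variety is a sum of morphisms from the factors.
\end{proof}

\subsection{Proof of Theorem \ref{D}}

By the last remark, (1) and (2) are equivalent by Theorem \ref{A}. Clearly (3) implies (4).

Assume (2). By the proof of Theorem \ref{A}, there are $k$ and $m$ such that the sections of $mN_k-\hs$ have no common zero on $X_k^\reg$. The tower and these sections are defined over the number field, and the same property holds modulo almost every prime $\mathfrak p$. Let $f:C\to X_{\bar{\mathfrak p}}$ be the normalization of an integral curve. It is generically an immersion, so it has lifts $f_{[j]}$ to the tower, and $f_{[k]}$ meets the regular locus. Differentiation gives nonzero maps $T_C\to f_{[j]}^*\oc_{X_j}(-1)$. The weights of $N_k$ are positive with sum $3^{k-1}$, and hence
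\[
\deg f^*\hs\leqslant m\deg f_{[k]}^*N_k\leqslant3^{k-1}m\,(2g(C)-2).
\]
This proves (3).

Finally assume (4), at a prime $\mathfrak p$ of residue characteristic $\ell$, and suppose that $C_1+C_2\subset X_\C$. This is an algebraic condition on a product of Hilbert schemes, so we may take the curves over $\overline\Q$. Components of their reductions are curves $\bar C_1,\bar C_2$ with $\bar C_1+\bar C_2\subset X_{\bar{\mathfrak p}}$. Everything is defined over a finite field $\mathbb F_q$, and we denote by $F$ the corresponding Frobenius endomorphism of the reduction of $A$.

We use the classical Frobenius twists of a correspondence. Choose a smooth projective curve $C$ with nonconstant maps $\alpha:C\to\bar C_1$ and $\beta:C\to\bar C_2$, and put
\[
f_e=\alpha+F^e\circ\beta:C\to X_{\bar{\mathfrak p}} .
\]
We measure degrees with a symmetric ample line bundle $L$ on the abelian variety. The function $f\mapsto\deg f^*L$ is a positive semidefinite quadratic form, and its value at $F^e\beta$ is $q^e\deg\beta^*L$. Thus $\deg f_e^*L\to\infty$.

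Let $\ell^t$ be the inseparable degree of $\alpha$. The maps which factor through the $(t+1)$-th relative Frobenius of $C$ form a group. For $e\gg0$ it contains $F^e\beta$ but not $\alpha$, so $f_e$ has inseparable degree at most $\ell^t$ over its image $C_e$. If $s_e$ is the separable degree, the Riemann--Hurwitz formula and (4) give
\[
2g(C)-2\geqslant s_e\,(2g(C_e)-2)\geqslant\varepsilon\,s_e\deg C_e\geqslant\varepsilon\,\ell^{-t}\deg f_e^*L .
\]
This fails for large $e$. Hence (4) implies (2).\qed

\end{document}
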